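# Quasi-linear Decoding of Reed–Muller and Multiplicity Codes on Grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decodes Reed–Muller and multiplicity codes on an arbitrary grid, up to exactly half the designed distance, in time quasi-linear in the size of the received word. It works over every field and for every degree, multiplicity and number of variables. This proves, in a strong form, a conjecture of Bhandari, Harsha, Kumar and Shankar, who asked for polynomial time. It also removes the randomisation, the loss in radius and the restriction on the degree from the near-linear Reed–Muller decoder of Kim and Kopparty.

## I. Introduction

We study the cost of recovering a multivariate polynomial from corrupted values on a grid. Let $S$ be a set of $n\ge2$ elements of a field $\mathbb F$. The multiplicity code of order $s$ and degree $d<sn$ records, at each point of $S^m$, the Taylor coefficients of order less than $s$ of a polynomial of degree at most $d$ [1]. The case $s=1$ is the Reed–Muller code. By the multiplicity Schwartz–Zippel lemma [2], the minimum distance is at least the *designed distance* $n^m(1-d/(sn))$. A word consists of
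$$L=n^m\binom{s+m-1}{m}$$
field elements.

When $S$ is a finite field, decoding can be reduced to the univariate case [3], [4]. For arbitrary $S$, Kim and Kopparty [5] gave the first polynomial-time decoder reaching half the distance, for $s=1$. They also gave a randomised near-linear version, which stops short of half the distance and needs $d/n$ bounded away from 1. Bhandari, Harsha, Kumar and Shankar [6] extended the exact decoder to all $s$, in time $(sn)^{O(s+m)}\binom{s+m-1}{m}$. This is not polynomial in $L$. They conjectured that polynomial time is possible for all $s$, and listed this first among their open problems.

We decode up to half the designed distance in $O(m^4L\log^4(sn))$ operations. Since $m\le\log_2L$ and $sn\le L$, this is $L\log^{O(1)}L$ uniformly in all parameters. Table I compares the results, with $\tilde O$ hiding logarithmic factors. The same algorithm handles erasures and grids with unequal sides. It also decodes every monomial code on a grid up to half its footprint bound, which covers Reed–Muller codes of degree $d\ge n$, products of Reed–Solomon codes and hyperbolic codes.

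| Algorithm | Codes | Radius / designed distance | Cost |
|---|---|---|---|
| [5] | $s=1$ | $1/2$ | $\tilde O(n^{m+2})$, or $\tilde O(n^3)$ if $m=2$ |
| [5], randomised | $s=1$, constant $d/n<1$ | $1/2-o(1)$ | $\tilde O(n^m)$ |
| [6] | all $s$ | $1/2$ | $(sn)^{O(s+m)}\binom{s+m-1}{m}$ |
| This article | all $s$ | $1/2$ | $O(m^4L\log^4(sn))$ |

*Table I. Unique decoding on an arbitrary grid $S^m$.*

Like [5] and [6], we recover the coefficients of the powers of one variable in decreasing order, using guesses obtained from axis-parallel lines. We add three things to this scheme.

- We describe the reliability of all derivatives at a point by one number. The resulting problem reduces to itself with no increase in total size, and this alone gives polynomial time.
- We solve the univariate problem in quasi-linear time, by a majority vote among the shortest vectors of a chain of $\mathbb F[x]$-modules.
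- We avoid decoding each line again for each coefficient. The decoder works with outdated information and tests whether that information sufficed. We prove that failed tests are rare.

Section II defines the codes and the weighted decoding problem, and Section III solves it in one variable. Section IV shows how to eliminate a variable. Section V gives the full decoder and its analysis, and Section VI concludes. A fast evaluation routine is deferred to the appendix.

## II. Polynomial Codes on Grids

Let $X=S_1\times\dots\times S_m$ with $S_j\subseteq\mathbb F$ and $n_j=|S_j|\ge2$. Put $N=|X|$ and $\bar n=\max_j n_j$. To split off the first variable we write
$$x=x_1,\quad S=S_1,\quad n=n_1,\quad X=S\times X',\quad N'=|X'|.$$

For a polynomial $f$, let $f^{(i)}(a)$ be the coefficient of $z^i$ in $f(a+z)$. Let $\operatorname{ord}$ denote the least total degree of a term, with $\operatorname{ord}0=\infty$, and put $\operatorname{mult}_af=\operatorname{ord}f(a+z)$. We write $y_+=\max(y,0)$.

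We count operations in $\mathbb F$ and on integers whose length is logarithmic in the input size. We use the following facts, valid over every field [7, Ch. 8–10]. Polynomials of degree $O(D)$ can be multiplied and divided in $O(D\log^2D)$ operations. Subproduct trees, radix conversion, Hermite evaluation and Hermite interpolation of total size $D$ cost $O(D\log^3D)$.

**Definition 1.** Let $1\le\kappa\le W$ be integers. A *word of type* $(W,\kappa)$ assigns to each $a\in X$ a polynomial $r_a\in\mathbb F[z_1,\dots,z_m]$ and an integer weight $0\le w_a\le W$. For a polynomial $f$, put $\mu_a(f)=\operatorname{ord}(f(a+z)-r_a)$ and
$$\operatorname{sc}(f)=\sum_{a\in X}\big(2\min(w_a,\kappa\mu_a(f))-w_a\big),\qquad \operatorname{dist}(f)=NW-\operatorname{sc}(f).$$
We call these the *score* and the *distance* of $f$. The *order* of the word is $s=\lceil W/\kappa\rceil$, and its *size* is $L=N\binom{s+m-1}{m}$.

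One should think of $w_a/\kappa$ as the precision, possibly fractional, to which $r_a$ is trusted. Terms of $r_a$ of degree at least $s$ do not affect the score and are not stored.

An ordinary received word has type $(s,1)$, with weight $0$ at erased points and weight $s$ elsewhere. If it differs from the encoding of $f$ by $t$ errors and $t'$ erasures, then
$$\operatorname{dist}(f)\le s(2t+t').\tag{1}$$

For $k\ge0$ put
$$W_k=nW-\kappa k,\qquad\kappa_k=\min(n\kappa,W_k).$$
Suppose $W_k>0$. The order of the type $(W_k,\kappa_k)$ is then
$$\lceil W/\kappa-k/n\rceil\le s-\lfloor k/n\rfloor.\tag{2}$$
Moreover, for $0\le w\le W_k$ and $\mu\in\mathbb N\cup\{\infty\}$,
$$\min(w,\kappa_k\mu)=\min(w,n\kappa\mu).\tag{3}$$
Indeed, if $\kappa_k\ne n\kappa$, then both sides are $0$ for $\mu=0$ and $w$ for $\mu\ge1$.

**Definition 2.** For $e\in\mathbb N^m$ define $\delta_{W,\kappa}(e)$ recursively. If $m=0$ it is $W$. Otherwise, with $k=e_1$, it is $\delta_{W_k,\kappa_k}(e_2,\dots,e_m)$ when $W_k>0$, and $0$ when $W_k\le0$. For an integer $\delta\ge1$, let $\mathcal P(W,\kappa,\delta)$ be the span of the monomials whose exponent satisfies $\delta_{W,\kappa}(e)\ge\delta$.

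Thus $\mathcal P(W,\kappa,\delta)$ consists of the sums $\sum_kx^kf_k(x_2,\dots,x_m)$, taken over $k$ with $W_k>0$, in which $f_k\in\mathcal P(W_k,\kappa_k,\delta)$.

**Lemma 3.**

1. $\delta_{W,\kappa}(e)\ge N\big(W-\kappa\sum_je_j/n_j\big)$.
2. If $W=\kappa$ and $e_j<n_j$ for all $j$, then $\delta_{W,\kappa}(e)=W\prod_j(n_j-e_j)$.
3. If $\delta_{W,\kappa}(e)>0$, then $\sum_j\lfloor e_j/n_j\rfloor<s$.

*Proof.* Use induction on $m$, with $k=e_1$. In the first claim the right-hand side equals $N'(W_k-n\kappa\sum_{j>1}e_j/n_j)$. This is non-positive if $W_k\le0$, and otherwise we use $\kappa_k\le n\kappa$. In the second claim, $\kappa_k=W_k=W(n-k)$. The third follows from (2). ∎

The next lemma is a weighted form of the bound in [2], with the same inductive proof. Related bounds in terms of leading monomials appear in [8], [9].

**Lemma 4.** For any word of type $(W,\kappa)$ and any distinct $f,g\in\mathcal P(W,\kappa,\delta)$,
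$$\operatorname{dist}(f)+\operatorname{dist}(g)\ge2\delta.$$
If $m=1$, any distinct polynomials $h,h'$ with $\deg(h-h')\le k$ satisfy
$$\operatorname{sc}(h)+\operatorname{sc}(h')\le2\kappa k.\tag{4}$$

*Proof.* At a point $a$ we may assume $\mu_a(f)\le\mu_a(g)$. The term of $g$ in the score is at most $w_a$, so the terms of $f$ and $g$ add up to at most
$$2\min(w_a,\kappa\mu_a(f))\le2\min(W,\kappa\operatorname{mult}_a(f-g)).$$
This gives (4). For the first claim it remains to show that each non-zero $h\in\mathcal P(W,\kappa,\delta)$ satisfies
$$\sum_{a\in X}\min(W,\kappa\operatorname{mult}_ah)\le NW-\delta.\tag{5}$$
For $m=0$ this says $W\ge\delta$, which holds because the space is non-zero.

For $m\ge1$, let $x^kh_k$ be the leading term of $h$ in $x$. Fix $b\in X'$, put $\mu=\operatorname{mult}_bh_k$, and choose $i$ with $|i|=\mu$ and $h_k^{(i)}(b)\ne0$. The coefficient $v(x)$ of $z^i$ in $h(x,b+z)$ has degree $k$, and $\operatorname{mult}_{(\alpha,b)}h\le\mu+\operatorname{mult}_\alpha v$. By (3), the points of $S\times\{b\}$ therefore contribute at most
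$$\min(nW,\ n\kappa\mu+\kappa k)=\kappa k+\min(W_k,\kappa_k\mu)$$
to (5). Summing over $b$ and applying induction to $h_k$ gives the bound $N'\kappa k+N'W_k-\delta=NW-\delta$. ∎

The following problem thus has at most one solution.

**Problem 5.** Given a word of type $(W,\kappa)$ and $\delta\ge1$, find $f\in\mathcal P(W,\kappa,\delta)$ with $\operatorname{dist}(f)<\delta$, together with its distance, or report that none exists.

## III. Weighted Decoding in One Variable

In this section $m=1$. Given $0\le k<sn$, we look for a polynomial $h$ with
$$\deg h\le k,\qquad\operatorname{sc}(h)>\kappa k.\tag{6}$$
By (4) there is at most one.

### A. A Chain of Modules

Following Forney [10], we write the word as an average of words with integer precisions. For $\theta=1,\dots,\kappa$ let $p_\alpha(\theta)=\lfloor(w_\alpha+\theta-1)/\kappa\rfloor$. These numbers sum to $w_\alpha$, and each equals $\lfloor w_\alpha/\kappa\rfloor$ or $\lceil w_\alpha/\kappa\rceil$. Hence $\sum_\theta\min(p_\alpha(\theta),\mu)=\min(w_\alpha,\kappa\mu)$ for all $\mu\in\mathbb N\cup\{\infty\}$, and so
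$$\operatorname{sc}(h)=\sum_{\theta=1}^{\kappa}\sum_{\alpha\in S}\big(2\min(p_\alpha(\theta),\mu_\alpha(h))-p_\alpha(\theta)\big).\tag{7}$$

The polynomials $G_\theta=\prod_\alpha(x-\alpha)^{p_\alpha(\theta)}$ form a chain under divisibility. List the roots of $G_\kappa$, with multiplicity, as $\beta_1,\dots,\beta_J$, in such a way that every $G_\theta$ is one of the products $V_j=\prod_{l\le j}(x-\beta_l)$. Here $J\le sn$. Let $\nu_j$ be the number of $\theta$ with $G_\theta=V_j$. Sorting the residues $w_\alpha\bmod\kappa$ gives the list and all the $\nu_j$.

Let $R$, of degree less than $J$, satisfy $R(\alpha+z)\equiv r_\alpha\pmod{z^{p_\alpha(\kappa)}}$ for all $\alpha$. Define
$$\mathcal M_j=\{(u,v)\in\mathbb F[x]^2: v\equiv uR\bmod V_j\},\qquad\deg_k(u,v)=\max(\deg u+k,\deg v).$$
The module $\mathcal M_j$ has the basis $(1,R),(0,V_j)$. The determinant of two independent vectors $y,y'\in\mathcal M_j$ is therefore a non-zero multiple of $V_j$, which gives
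$$\deg_ky+\deg_ky'\ge j+k.\tag{8}$$
Call a basis *reduced* if it attains equality in (8).

Reduced bases $B_j$, written as matrices of rows, can be computed one after another. Start with $B_0=I$. Let $E_{j-1}=B_{j-1}(-R,1)^{\top}/V_{j-1}$ be the column of *residuals*. The vector $(0,V_{j-1})\in\mathcal M_{j-1}$ has residual 1, so $E_{j-1}(\beta_j)\ne0$.

Among the rows whose residual does not vanish at $\beta_j$, choose one of least degree as the pivot. Subtract a scalar multiple of it from the other row so that the residual of that row vanishes at $\beta_j$. Then multiply the pivot by $x-\beta_j$. This gives $B_j=T_jB_{j-1}$, where $T_j$ has degree 1 and determinant $x-\beta_j$.

The rows of $B_j$ lie in $\mathcal M_j$ and have determinant $V_j$, so they form a basis. The degree of the pivot rises by one. The other degree does not rise, and by (8) it cannot fall. Hence $B_j$ is reduced and we know its row degrees.

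Let $d_j\le d_j'$ be these degrees. Let $\ell_j\subset\mathbb F(x)^2$ be the one-dimensional subspace spanned by a row of degree $d_j$, and give it the *vote* $c_j=\nu_j(d_j'-d_j)$. For a one-dimensional subspace $\ell$, put $\chi_j(\ell)=c_j$ if $\ell=\ell_j$, and $\chi_j(\ell)=-c_j$ otherwise.

**Lemma 6.** If $h$ satisfies (6) and $\ell$ is spanned by $(1,h)$, then $\sum_{j=1}^J\chi_j(\ell)>0$.

*Proof.* Let $\Lambda_j=V_j/\gcd(V_j,R-h)$ and $\gamma_j=j-k-2\deg\Lambda_j$. When $G_\theta=V_j$, the inner sum in (7) is $j-2\deg\Lambda_j$. Therefore
$$0<\operatorname{sc}(h)-\kappa k=\sum_{j=0}^J\nu_j\gamma_j\le\sum_{j=1}^J\nu_j\gamma_j,$$
since $\gamma_0=-k\le0$.

The vector $y=(\Lambda_j,\Lambda_jh)$ lies in $\mathcal M_j$, and $\gamma_j=d_j+d_j'-2\deg_ky$. If $\ell=\ell_j$, then $y$ is a polynomial multiple of the row of degree $d_j$, so $\gamma_j\le d_j'-d_j$. Otherwise (8) gives $\deg_ky\ge d_j'$, so $\gamma_j\le-(d_j'-d_j)$. In both cases $\nu_j\gamma_j\le\chi_j(\ell)$. ∎

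### B. Counting the Votes

Writing down all the $B_j$ could take quadratic time. We instead count the votes during a divide-and-conquer computation, expressing each candidate in a nearby basis where its degree is small.

**Proposition 7.** In $O(sn\log^3(sn))$ operations we can find the polynomial satisfying (6), with its score, or decide that there is none.

*Proof.* If $J=0$, all scores vanish and there is no solution. Otherwise we use a recursive procedure on intervals $(i,j]$. Its input is the pair of row degrees of $B_i$, together with $E_i\bmod V_j/V_i$. It returns $T=T_j\cdots T_{i+1}$, the row degrees of $B_j$, a non-zero row vector $y$ of degree at most $j-i$, and an integer $c\ge0$. These satisfy, for every $\ell$,
$$\sum_{i<l\le j}\chi_l(\ell)\le\begin{cases}c&\text{if }yB_i\in\ell,\\-c&\text{otherwise.}\end{cases}\tag{9}$$

If $j=i+1$, compute $T_j$ as above. Take $c=c_j$, and let $y$ be the row of $T_j$ with $yB_i\in\ell_j$.

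For a longer interval, let $l$ be its midpoint and let $T',y_1,c'$ be the output for $(i,l]$. Since $T'E_i=(V_l/V_i)E_l$, a modular product and an exact division give $E_l\bmod V_j/V_l$. Let $T'',y_2,c''$ be the output for $(l,j]$. Put $T=T''T'$ and $\tilde y_2=y_2T'$.

If $\det(y_1,\tilde y_2)=0$, return $y_1$ with $c=c'+c''$. Otherwise return whichever of $y_1,\tilde y_2$ has the larger count, with $c=|c'-c''|$. Adding the two instances of (9) proves (9) for $(i,j]$.

Given the subproduct tree, combining two halves takes a constant number of operations on polynomials of degree $O(j-i)$. The total cost is thus $O(sn\log^3(sn))$.

For the interval $(0,J]$ we have $B_0=I$. By Lemma 6 and (9), the returned vector $y=(u,v)$ satisfies $v=uh$ if $h$ exists. We finish by dividing and checking (6) with one Hermite evaluation. ∎

This solves Problem 5 for $m=1$. If $nW<\delta$, only $f=0$ needs to be checked. Otherwise the space consists of the polynomials of degree at most $k=\lfloor(nW-\delta)/\kappa\rfloor$, and $\operatorname{dist}(f)<\delta$ implies (6).

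**Remark 8.** The basis update and its divide-and-conquer form are standard [11], [12]. Cancelling opposing votes is the idea of Boyer and Moore [13]. For $s=1$, the task is generalised minimum distance decoding, for which [14], [15] give quadratic algorithms that update a solution as erasures change.

## IV. Eliminating One Variable

From now on $m\ge2$. Let $K<sn$ be the largest $k$ with $W_k>0$. The decoder runs through *steps* $k=K,\dots,0$. At step $k$ it accepts a polynomial $p_k\in\mathcal P(W_k,\kappa_k,\delta)$ as the coefficient of $x^k$. We put $p_k=0$ for $k>K$. When Problem 5 has a solution, we denote it by $f=\sum_kx^kf_k$.

### A. Lines and Rows

We call $b\in X'$ a *line*, identifying it with $S\times\{b\}$. A *row* is a pair $(b,i)$ with $i\in\mathbb N^{m-1}$ and $|i|<s$. Its *level* is $|i|$.

Write $z'=(z_2,\dots,z_m)$. As in [6], each row carries a univariate word. At $\alpha\in S$, its polynomial is the coefficient of $z'^i$ in $r_{(\alpha,b)}$, and its weight is $(w_{(\alpha,b)}-\kappa|i|)_+$. We regard it as a word of type $(W,\kappa)$.

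The corresponding part of $f$ is $f_{b,i}(x)=\sum_kf_k^{(i)}(b)x^k$. Let $\sigma_{b,i}$ be its score against the word of the row. Let $\sigma_b$ be the contribution of the line $b$ to $\operatorname{sc}(f)$.

**Lemma 9.** For every row, $\sigma_b\le n\kappa|i|+\sigma_{b,i}$.

*Proof.* Fix $\alpha$, and let $w,\mu$ be the weight and multiplicity at $(\alpha,b)$. Let $\tilde w,\tilde\mu$ be those of the row at $\alpha$, so that $\mu\le|i|+\tilde\mu$. If $w\ge\kappa|i|$, then
$$2\min(w,\kappa\mu)-w\le\kappa|i|+2\min(\tilde w,\kappa\tilde\mu)-\tilde w.$$
If $w<\kappa|i|$, the same inequality holds, because its left side is at most $w$ and its right side is $\kappa|i|$. Now sum over $\alpha$. ∎

At step $k$, call $h\in\mathbb F[x]$ *admissible* for the row $(b,i)$ if its coefficient of $x^l$ is $p_l^{(i)}(b)$ for all $l>k$. Each row stores an integer $U_{b,i}$ and is either *live* or *idle*. A live row also stores a candidate polynomial. This state changes in two ways.

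- **Decoding a row at step $k$.** Subtract the known terms of degree above $k$ from its word and apply Proposition 7. If an admissible polynomial has score above $\kappa k$, the row becomes live, with that candidate and with $U_{b,i}$ equal to its score. Otherwise the row becomes idle, with $U_{b,i}=\kappa k$.
- **Retiring a row at the end of step $k$.** If the row is live and the coefficient of $x^k$ in its candidate differs from $p_k^{(i)}(b)$, it becomes idle, and $U_{b,i}$ is replaced by $2\kappa k-U_{b,i}$.

An idle row is *overdue* at step $k$ if $U_{b,i}>\kappa k$. All rows are decoded at step $K$. After that, only overdue rows are ever decoded.

**Lemma 10.** At step $k$, every admissible polynomial has score at most $U_{b,i}$. The candidate of a live row is admissible and has score $U_{b,i}>\kappa k$. After the initial decoding, $U_{b,i}$ never increases.

*Proof.* The first two claims hold after decoding, by (4). They persist because the admissible set shrinks as $k$ decreases. When a row is retired at step $k$, each remaining admissible polynomial differs from the candidate by a polynomial of degree $k$, so (4) gives the new bound.

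Retiring lowers $U_{b,i}$. Decoding an overdue row replaces $U_{b,i}$ either by $\kappa k$ or by the score of an admissible polynomial, and neither exceeds the old value. ∎

### B. A Word for the Next Coefficient

At step $k$, let $\omega_{b,i}=U_{b,i}-\kappa k$ for live rows and $\omega_{b,i}=0$ for idle rows. Define
$$w_b'=\min_i\big(n\kappa|i|+\omega_{b,i}\big),\qquad u_b=\min_i\big(n\kappa|i|+(U_{b,i}-\kappa k)_+\big).$$
We call $\eta_b=u_b-w_b'\ge0$ the *debt* of the line $b$, and put $\eta=\sum_b\eta_b$. The debt bounds the loss caused by leaving overdue rows undecoded.

Let $r_b'$ be the polynomial whose coefficient of $z'^i$ is the coefficient of $x^k$ in the candidate of $(b,i)$, or zero if that row is idle. The row $i=0$ shows that $w_b'\le W_k$. Hence $(r',w')$ is a word of type $(W_k,\kappa_k)$ on $X'$. We call it the *child word* and denote its distance function by $\operatorname{dist}'$.

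In the rest of this section, assume that $f$ exists and that $p_l=f_l$ for all $l>k$. Let $\mu_b=\operatorname{ord}(f_k(b+z')-r_b')$. By (3), the contribution of $b$ to the score of $f_k$ against the child word is
$$\sigma_b'=2\min(w_b',n\kappa\mu_b)-w_b'.$$
Put $g_b=\sigma_b-\kappa k$. Lemmas 9 and 10 give $g_b\le u_b$. Since $N'W_k=NW-N'\kappa k$, we also have
$$\operatorname{dist}'(f_k)=\operatorname{dist}(f)-\sum_b(\sigma_b'-g_b).\tag{10}$$
Say that $b$ is *misled* if $n\kappa\mu_b<w_b'$.

**Lemma 11.** If $b$ is not misled, then $\sigma_b'-g_b=w_b'-g_b\ge-\eta_b$. If $b$ is misled, then $\sigma_b'-g_b\ge\eta_b$, and some live row of level $\mu_b$ on $b$ has a wrong coefficient of $x^k$.

*Proof.* The first claim follows from $g_b\le u_b$.

Suppose $b$ is misled. Then $\mu_b<s$, because $w_b'\le nW$. So there is a row $(b,i)$ with $|i|=\mu_b$ at which $r_b'$ disagrees with $f_k^{(i)}(b)$. Write $\omega=\omega_{b,i}$. From $n\kappa\mu_b<w_b'\le n\kappa\mu_b+\omega$ we get $\omega>0$, so the row is live.

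By (4), $\sigma_{b,i}\le\kappa k-\omega$, and Lemma 9 gives $g_b\le n\kappa\mu_b-\omega$. As $u_b\le n\kappa\mu_b+\omega$, we obtain
$$\sigma_b'-g_b\ge(2n\kappa\mu_b-w_b')-(n\kappa\mu_b-\omega)\ge u_b-w_b'.\qquad∎$$

Now solve Problem 5 for the child word, with the same $\delta$. Say that this call *passes* if it returns a polynomial $p$ with $\operatorname{dist}'(p)+\eta\le\delta$.

**Proposition 12.** If the call passes, then $p=f_k$. If $\eta=0$, the call passes. If it does not pass, then
$$\sum_b(\sigma_b'-g_b-\eta_b)<0.\tag{11}$$

*Proof.* By (10) and Lemma 11, $\operatorname{dist}'(f_k)\le\operatorname{dist}(f)+\eta<\delta+\eta$. By Lemma 4, every other $p\in\mathcal P(W_k,\kappa_k,\delta)$ has $\operatorname{dist}'(p)>\delta-\eta$. This proves the first two claims.

If $\operatorname{dist}'(f_k)+\eta<\delta$, the call returns $f_k$ and passes. So a call that does not pass has $\operatorname{dist}'(f_k)+\eta\ge\delta>\operatorname{dist}(f)$. By (10), this is (11). ∎

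**Remark 13.** For $s=1$, with every row decoded at every step, this is the reduction of [5]. For larger $s$, the fractional words of [6] retain a weight for each derivative. Here they are merged into the single weight $w_b'$, which makes the child word another instance of Problem 5.

## V. Fast Decoding

### A. The Algorithm

Group the steps into *phases* according to the value of $\lfloor k/n\rfloor$. There are at most $s$ phases, each with at most $n$ steps.

A line is *in debt* if $\eta_b>0$. In that case no live row attains the minimum defining $w_b'$. Hence $w_b'=n\kappa j$, where $j$ is the level of an idle row, and all rows on $b$ of lower level are live. We call $j$ the *level of the debt*.

To *settle* means to decode, on each line in debt, the overdue rows at the level of its debt. Put $Q=20\lceil\log_2n\rceil$. Let $A\ge1$ be a parameter that stays fixed throughout the recursion.

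**Algorithm 1 (Decode).**

*Input:* a word of type $(W,\kappa)$ and an integer $\delta\ge1$.

*Output:* the solution of Problem 5 with its distance, or failure.

1. If $m=1$, solve the problem as in Section III and return.
2. Decode every row at step $K$.
3. For $k=K,\dots,0$:
   - (a) Let $B$ be the set of lines in debt. If $k$ is the first step of its phase, set $Z=0$.
   - (b) If $k$ is the first step of its phase, or if $n|B|\le AQN'$, settle.
   - (c) Call Decode on the child word. If the call passes, let $p_k$ be its result and go to (f).
   - (d) If $\eta=0$, fail. Otherwise record a *rejection* and add $|B|$ to $Z$. If now $Z>QN'$, fail.
   - (e) Settle, and call Decode on the new child word. Fail if that call fails. Otherwise let $p_k$ be its result.
   - (f) Compute all the values $p_k^{(i)}(b)$ and retire the rows that they contradict.
4. Put $p=\sum_kx^kp_k$. Return $p$ and its distance if $\operatorname{dist}(p)<\delta$, and fail otherwise.

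We count every execution of "settle" as a *settlement*, even when it has nothing to decode. By Lemma 10, $u_b$ rises by at most $\kappa$ from one step to the next, and it does not rise during a settlement.

**Lemma 14.** Immediately after a settlement, all debts are zero. If the latest settlement before step $k$ took place at step $k_0$, then at the start of step $k$ every line has
$$\eta_b\le\kappa(k_0-k)\le n\kappa.\tag{12}$$

*Proof.* No row is overdue at step $K$, so the first claim holds there. Assume it holds at $k_0$. Let $b$ be in debt at the start of step $k$, and let $(b,i)$ be an idle row with $w_b'=n\kappa|i|$.

If this row was idle after the settlement at $k_0$, then at that time $u_b=w_b'\le n\kappa|i|$. Since then $u_b$ has risen by at most $\kappa(k_0-k)$. If it was live, it has since been retired, so $U_{b,i}<\kappa k_0$. In either case $u_b\le n\kappa|i|+\kappa(k_0-k)$. Every phase starts with a settlement, so $k_0-k\le n$. This proves (12).

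Now suppose we settle at step $k$, and that $b$ has a debt of level $j$. By (12), $u_b\le n\kappa(j+1)$, and this remains true afterwards. After the settlement, no row on $b$ of level at most $j$ is overdue. If such a row attains the new $w_b'$, then $u_b\le w_b'$. Otherwise $w_b'\ge n\kappa(j+1)\ge u_b$. ∎

### B. The Number of Rejections

Fix a phase, with first step $k_0$. In this subsection, "in debt" and "misled" refer to the state at the start of a step of this phase other than $k_0$. We assume that $f$ exists, and that recursive calls are answered correctly. By Proposition 12, every accepted $p_k$ then equals $f_k$.

**Lemma 15.** During the phase, all debts of a given line have the same level. There is at most one step at which the line is both in debt and misled.

*Proof.* Suppose $b$ has a debt of level $j$ at step $k$. By (12), $u_b\le n\kappa j+\kappa(k_0-k)$ at that step. Hence $u_b<n\kappa(j+1)$ for the rest of the phase, so no later debt has level above $j$.

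At step $k$, every row on $b$ of level below $j$ is live and has $\omega_{b,i}\ge n\kappa$. Equivalently, $U_{b,i}\ge\kappa(k+n)$. If such a row is retired at step $k$ or later, its bound drops to at most $\kappa(k-n)$. For the rest of the phase it is then idle and not overdue.

A later debt of level $j'<j$ would require an idle row of level $j'$. That row is not overdue, so $u_b\le n\kappa j'=w_b'$, a contradiction. This proves the first claim.

If $b$ is also misled at step $k$, then $\mu_b<j$. By Lemma 11, a row of level $\mu_b$ is retired at the end of that step. It keeps $w_b'<n\kappa j$ for the rest of the phase. By the first claim, $b$ is not in debt again. ∎

The next proposition is the reason why postponing work is cheap. A line that is far from needing attention contributes a surplus to (11). A rejection therefore forces many lines to be close to needing attention, and each line can be close only logarithmically often.

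**Proposition 16.** The sum of $|B|$ over the rejections in one phase is at most $QN'$.

*Proof.* Let $k_0>k_1>\cdots$ be the steps of the phase at which a settlement or a rejection occurs. For a line that is in debt at some step, let $j_b$ be the level given by Lemma 15, and define the real number
$$\zeta_b=(\sigma_b-n\kappa j_b)/\kappa.$$
Whenever this line is in debt at step $k$, we have $w_b'-g_b=\kappa(k-\zeta_b)$.

Consider a rejection at $k_t$, and put $\tau=k_{t-1}-k_t$. Let $\xi_b=\sigma_b'-g_b-\eta_b$. By Lemma 11, $\xi_b\ge0$ if $b$ is misled or is not in debt. For every other line, Lemma 11 and (12) give
$$\xi_b=\kappa(k_t-\zeta_b)-\eta_b,\qquad\eta_b\le\kappa\tau,\qquad k_t-\zeta_b\ge-\tau.$$
Call such a line *near* if $k_t-\zeta_b\le3\tau$, and *far* otherwise. Near lines have $\xi_b\ge-2\kappa\tau$, and far lines have $\xi_b>2\kappa\tau$. By (11), there are fewer far lines than near lines. Consequently
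$$|B|\le2\,\#\{\text{near lines}\}+\#\{\text{misled lines in }B\}.\tag{13}$$

Now fix $b$ and put $y_t=k_t-\zeta_b$. This sequence decreases by at least 1 at each index. If $b$ is near at index $t$, then
$$y_{t-1}\ge0,\qquad y_t\le\tfrac34y_{t-1},\qquad y_t\le3n.$$
The last two inequalities allow at most $1+\log_{4/3}(3n)$ such indices with $y_t\ge1$. The first allows at most two with $y_t<1$.

Sum (13) over the rejections and apply Lemma 15. Each line contributes at most
$$2\big(3+\log_{4/3}(3n)\big)+1\le15+5\log_2n\le Q.\qquad∎$$

### C. Correctness and Complexity

**Theorem 17.** Algorithm 1 solves Problem 5. With $A=m$, on a word of order $s$ and size $L$, it uses
$$O\big(m^4L\log^4(s\bar n)\big)$$
operations, whether or not a solution exists.

*Proof.* We prove correctness by induction on $m$, the case $m=1$ being in Section III. Any output lies in $\mathcal P(W,\kappa,\delta)$ and has been checked in step 4.

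Suppose that $f$ exists. By Proposition 12, a call that passes returns $f_k$, and a call made with $\eta=0$ passes. By Lemma 14, the call in (e) has $\eta=0$. By Proposition 16, the counter $Z$ never exceeds $QN'$. Hence the algorithm does not fail, and it returns $f$.

For the cost, put $\lambda=\log_2(s\bar n)$, using the original $s$. By (2), orders do not increase in the recursion. Consider one call with $m\ge2$, and let $m,s,L$ temporarily denote its own parameters. The number of rows is $\rho=N'\binom{s+m-2}{m-1}$, and
$$sn\rho=\frac{sm}{s+m-1}\,L\le mL.\tag{14}$$

*Work outside settlements.* Decoding a row costs $O(sn\lambda^3)$, so step 2 costs $O(mL\lambda^3)$. Forming a child word and updating the rows costs $O(m\rho)$, including index arithmetic. By Lemma 3 and Lemma 20 in the appendix, the evaluation in (f) costs $O(m^2\rho\lambda^3)$ and the one in step 4 costs $O(m^2L\lambda^3)$. There are at most $sn$ steps, so by (14) all of this costs $O(m^3L\lambda^3)$.

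*Settlements.* In one phase, the first settlement treats at most $N'$ lines. The other settlements in (b) treat at most $AQN'$ lines in total. Those in (e) treat at most $QN'$, by the test in (d).

Treating a line means decoding rows of a single level, and a level has at most $\binom{s+m-3}{m-2}$ rows. We have
$$s\binom{s+m-3}{m-2}\le m\binom{s+m-2}{m-1}.$$
Over all phases we therefore decode $O(AQm\rho)$ rows. By (14), this costs $O(Am^2L\lambda^4)$.

*Recursive calls.* A rejection has $\eta>0$, so no settlement took place in (b), and $|B|>AQN'/n$. The test in (d) thus allows at most $n/A$ executions of (e) per phase. By (2), calls in the phase $\lfloor k/n\rfloor=\varphi$ have order at most $s-\varphi$. The total size of all the recursive calls is therefore at most
$$\Big(1+\frac1A\Big)nN'\sum_{\varphi=0}^{s-1}\binom{s-\varphi+m-2}{m-1}=\Big(1+\frac1A\Big)L.$$

Return to the original parameters and take $A=m$. The calls at any fixed depth have total size at most $(1+1/m)^mL<3L$. Each call costs $O(m^3\lambda^4)$ per unit of size, apart from its own recursive calls, and there are $m$ depths. This gives the stated bound.

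Finally, the weight bound at depth $j$ is at most $Wn_1\cdots n_j$. For $W=s$, all integers in the computation therefore have $O(\log L)$ bits. For general $W$ they have $O(\log(WL))$ bits. ∎

The results announced in the introduction follow.

**Corollary 18.** Let $\mathbb F$ be any field, let $S\subseteq\mathbb F$ have $n\ge2$ elements, and let $m,s\ge1$ and $0\le d<sn$. The multiplicity code of order $s$ and degree $d$ on $S^m$ can be decoded from $t$ errors and $t'$ erasures whenever
$$2t+t'<n^m\Big(1-\frac d{sn}\Big).$$
The decoder is deterministic and uses $O\big(m^4n^m\binom{s+m-1}{m}\log^4(sn)\big)$ operations.

*Proof.* Take $\delta=n^{m-1}(sn-d)$. By Lemma 3, every polynomial of degree at most $d$ lies in $\mathcal P(s,1,\delta)$. By (1), the transmitted polynomial has distance less than $\delta$. Apply Theorem 17. ∎

**Corollary 19.** Let $\Delta$ be a non-empty set of exponents with $e_j<n_j$ for all $j$, and put
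$$\delta=\min_{e\in\Delta}\prod_j(n_j-e_j).$$
The code spanned by the evaluations on $X$ of the monomials with exponents in $\Delta$ can be decoded from $t$ errors and $t'$ erasures whenever $2t+t'<\delta$. The decoder is deterministic and uses $O(m^4N\log^4\bar n)$ operations.

*Proof.* By Lemma 3, these monomials lie in $\mathcal P(1,1,\delta)$. Apply (1) and Theorem 17. ∎

If the set of monomials is closed under taking divisors, this $\delta$ is the true minimum distance. To see this, take a minimising $e$ and multiply, for each $j$, $e_j$ distinct factors $x_j-\alpha$ with $\alpha\in S_j$. The product is a codeword of weight $\delta$.

## VI. Conclusion

Reed–Muller and multiplicity codes on arbitrary grids can be decoded up to half their designed distance in deterministic quasi-linear time, with no restriction on the field or the parameters. In particular, the conjecture of [6] holds.

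Over a finite field $\mathbb F_q$, our bounds give bit complexity $L\cdot\operatorname{polylog}(L,q)$. Over $\mathbb Q$ they count arithmetic operations and do not account for coefficient growth. We have not tried to minimise the powers of $m$ and of the logarithm, and the algorithm has not been implemented. The test of Proposition 12 relies on uniqueness of the solution, so the method does not directly give a list decoder.

## Appendix: Evaluation on a Grid

The decoder needs the Taylor coefficients of a polynomial at all points of a grid. Coxon [16] gives quasi-linear algorithms of this kind for encoding multiplicity codes. We prove the version used above.

**Lemma 20.** Suppose that every monomial of $f$ satisfies $\sum_j\lfloor e_j/n_j\rfloor<s$. Then all the values $f^{(i)}(a)$ with $a\in X$ and $|i|<s$ can be computed in $O(m^2L\log^3(s\bar n))$ operations, where $L=N\binom{s+m-1}{m}$.

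*Proof.* There are exactly $L$ permitted monomials. The case $m=1$ is Hermite evaluation. For $m>1$, put $V=\prod_{\alpha\in S}(x-\alpha)$. Apply radix conversion to the coefficient of each monomial in $x_2,\dots,x_m$, to obtain
$$f=\sum_{j<s}V^j\sum_{l<n}x^lf_{j,l}(x_2,\dots,x_m).$$
These conversions have total size $L$. Only powers $x^k$ with $k\ge jn$ contribute to $f_{j,l}$, so $f_{j,l}$ satisfies the hypothesis with $s-j$ in place of $s$.

Recursively compute the Taylor coefficients of $f_{j,l}$ of order below $s-j$ on $X'$. These subproblems also have total size $L$.

For each $b\in X'$ and each $i\in\mathbb N^{m-1}$ with $|i|<s$, the coefficient of $z'^i$ in $f(x,b+z')$ is congruent modulo $V^{s-|i|}$ to
$$\sum_{j<s-|i|}V^j\sum_{l<n}x^lf_{j,l}^{(i)}(b).$$
Convert this polynomial to the monomial basis and evaluate it to order $s-|i|$ on $S$. These univariate problems have total size $\sum_{b,i}n(s-|i|)=L$.

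Each of the $m$ depths therefore costs $O(L\log^3(s\bar n))$ operations on polynomials, and $O(mL)$ operations for indexing. ∎

## References

[1] S. Kopparty, S. Saraf and S. Yekhanin, "High-rate codes with sublinear-time decoding," *J. ACM*, vol. 61, no. 5, 2014.

[2] Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, "Extensions to the method of multiplicities, with applications to Kakeya sets and mergers," *SIAM J. Comput.*, vol. 42, no. 6, 2013.

[3] R. Pellikaan and X.-W. Wu, "List decoding of $q$-ary Reed–Muller codes," *IEEE Trans. Inf. Theory*, vol. 50, no. 4, 2004.

[4] S. Kopparty, "Some remarks on multiplicity codes," arXiv:1505.07547, 2015.

[5] J. Y. Kim and S. Kopparty, "Decoding Reed–Muller codes over product sets," *Theory of Computing*, vol. 13, no. 21, pp. 1–38, 2017; arXiv:1511.07488.

[6] S. Bhandari, P. Harsha, M. Kumar and A. Shankar, "Algorithmizing the multiplicity Schwartz–Zippel lemma," *TheoretiCS*, article 29, 2025; arXiv:2111.11072.

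[7] J. von zur Gathen and J. Gerhard, *Modern Computer Algebra*, 3rd ed. Cambridge University Press, 2013.

[8] O. Geil and T. Høholdt, "Footprints or generalized Bezout's theorem," *IEEE Trans. Inf. Theory*, vol. 46, no. 2, 2000.

[9] O. Geil and C. Thomsen, "List decoding of a class of affine variety codes," arXiv:1101.4999, 2011.

[10] G. D. Forney, "Generalized minimum distance decoding," *IEEE Trans. Inf. Theory*, vol. 12, no. 2, 1966.

[11] B. Beckermann and G. Labahn, "A uniform approach for the fast computation of matrix-type Padé approximants," *SIAM J. Matrix Anal. Appl.*, vol. 15, no. 3, 1994.

[12] C.-P. Jeannerod, V. Neiger, É. Schost and G. Villard, "Computing minimal interpolation bases," *J. Symbolic Comput.*, vol. 83, 2017.

[13] R. S. Boyer and J S. Moore, "MJRTY: A fast majority vote algorithm," in *Automated Reasoning: Essays in Honor of Woody Bledsoe*. Kluwer, 1991.

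[14] R. Kötter, "Fast generalized minimum-distance decoding of algebraic-geometry and Reed–Solomon codes," *IEEE Trans. Inf. Theory*, vol. 42, no. 3, 1996.

[15] S. Kampf and M. Bossert, "A fast generalized minimum distance decoder for Reed–Solomon codes based on the extended Euclidean algorithm," arXiv:1006.0170, 2010.

[16] N. Coxon, "Fast systematic encoding of multiplicity codes," arXiv:1704.07083, 2017.
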